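\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dbar}{\overline\partial}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}
\begin{center}
{\LARGE\bf The nonalgebraic part\\[6pt] of a compact K\"ahler manifold}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\small\hspace{0.10\linewidth}
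\begin{minipage}[t]{0.85\linewidth}
{\bf Abstract}\\
Every non-uniruled compact K\"ahler manifold is shown to have a generically
finite cover which is the product of simple symplectic varieties and of a
family of complex tori over a projective base. When the canonical bundle is
nef, the nonprojective hyperk\"ahler factors split off biholomorphically on a
finite \'etale cover. We then extend Kodaira's embedding criterion to
intermediate ranks: a pseudo-effective line bundle of numerical dimension $k$
forces the existence of $k$ algebraically independent meromorphic functions.
This holds for all non-uniruled manifolds, and for the uniruled ones whose
algebraic reduction involves no torus. The proofs start from the abundance
theorems announced in 2026, and use cycle spaces, holomorphic $2$-forms, and
the positivity of direct images.
\end{minipage}}

\section{Introduction}

Throughout, $X$ is a connected compact K\"ahler manifold, $a(X)$ is its
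algebraic dimension, and $X\dashrightarrow B$ is its algebraic reduction, so
that $B$ is projective of dimension $a(X)$. A {\em cover} of $X$ is a dominant,
generically finite meromorphic map $X'\dashrightarrow X$ from an irreducible
compact space in Fujiki's class $\mathcal C$. Covers preserve $a(X)$. A
{\em fibration} is a surjective map with connected fibres. {\em General}
(resp.\ {\em very general}) points are those outside one (resp.\ countably
many) proper analytic subsets.

The aim of the bimeromorphic classification is to describe $X$ in terms of
projective geometry and of a few transcendental models. Kodaira did this for
surfaces: a nonprojective one is elliptic over a curve, or bimeromorphic to a
torus or a $K3$ surface. Fujiki \cite{Fu83} treated threefolds, except for the
simple\footnote{$X$ is {\em simple} if $\dim X>1$ and no subvariety other than
$X$ and a point passes through a very general point.} ones. Campana, Demailly
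and Verbitsky \cite{CDV} stated the conjecture that simple manifolds come from
tori or from symplectic varieties, and proved it for threefolds without
subvarieties; see \cite{CHP} for simple threefolds, and \cite{Ca26} for
fourfolds without subvarieties. This conjecture now follows in all dimensions
from the abundance theorem of \cite{OAI1,OAI2}, the minimal model program
\cite{HX,LR} and the decomposition theorem \cite{BGL}.

Two questions remain: how the simple pieces are assembled in an arbitrary
$X$, and how the size of the algebraic part can be read off from positivity.
The following theorem answers the first one when $X$ is not uniruled.

\begin{theorem}\label{A}
Let $X$ be a non-uniruled compact K\"ahler manifold. Then $X$ has a cover
\[
S_1\times\dots\times S_k\times Y\dashrightarrow X\qquad(k\geq0),
\]
where each $S_j$ is a simple irreducible symplectic
variety\/\footnote{An {\em irreducible symplectic variety} is a normal compact
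K\"ahler space with rational singularities and a symplectic form $\sigma$ on
its regular locus, such that $\sigma$ generates the algebra of reflexive forms
of every quasi-\'etale cover (that is, finite cover \'etale in codimension
one).} containing no divisor, and $Y$ is a compact K\"ahler manifold with a
holomorphic fibration onto a projective variety of dimension $a(X)$ whose
general fibres are complex tori.
\end{theorem}

Thus one fibration in tori always suffices, and the symplectic pieces are
direct factors. An arbitrary $X$ is fibred in rationally connected varieties
over a non-uniruled manifold, to which the theorem applies. For minimal
manifolds there is a biregular statement, which extends part of the
Beauville--Bogomolov decomposition from $c_1(X)=0$ to nef $K_X$.

\begin{theorem}\label{B}
If $K_X$ is nef, a finite \'etale cover of $X$ is biholomorphic to
$H\times Y$, where $H$ is a product of nonprojective irreducible
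hyperk\"ahler manifolds, and all hyperk\"ahler factors of the general Iitaka
fibre of $Y$ are projective.
\end{theorem}

We turn to the second question. Let $\nu(L)$ be the numerical dimension of a
pseudo-effective line bundle $L$. The theorems of Kodaira, Siu, Demailly and
Boucksom say that $X$ is projective if $\nu(L)=\dim X$ (see \cite{Bou02} and
\cite[\S2]{CDV}). We obtain the analogue for all values of $\nu(L)$. Call a
manifold {\em strongly regular} if none of its smooth covers carries a nonzero
holomorphic $1$-form. This forces the algebraic dimension to be zero, since a
map to $\PP^1$ lifts, on a cover, to an elliptic curve. A $K3$ surface without
curves is strongly regular, and so is every rationally connected fibration
over it.

\begin{theorem}\label{C}
Assume either that $X$ is not uniruled, or that the very general fibre of its
algebraic reduction is strongly regular. Then
\[
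a(X)=\max\{\nu(L)\ ;\ L \text{ a pseudo-effective line bundle on } X\}.
\]
\end{theorem}

In particular, on such an $X$, a semipositive line bundle whose curvature has
rank $k$ at one point yields $k$ independent meromorphic functions. Some
hypothesis is necessary (Remark~\ref{sharp}). The uniruled case, where
abundance gives no direct information, rests on the next result.

\begin{theorem}\label{D}
On a strongly regular compact K\"ahler manifold, every pseudo-effective class
in $\NS(X)_\R$ has numerical dimension zero. In particular, every nef line
bundle is torsion.
\end{theorem}

The proofs are completed in Corollaries \ref{corA}, \ref{corB}, \ref{corC} and
\ref{corD} respectively. They depend on the 2026 preprints just mentioned and
on \cite{OAI3}, through Theorems \ref{mmp} and \ref{genab} only.

Here is the closest earlier work. For $a(X)=0$, Theorem~\ref{A} is a direct
consequence of these preprints and of \cite{BGL}. Campana \cite{Ca26} had
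obtained this case conditionally, together with a description of a general $X$
by a tower of four fibrations. The use of $2$-forms to trivialize nonprojective
hyperk\"ahler families is due to him \cite{Ca06}. Hacon and Wang \cite{HW} use
bivectors tangent to the Iitaka fibration, like the one in our proof of
Theorem~\ref{B}, to construct algebraic approximations. For smooth
hyperk\"ahler manifolds, Theorem~\ref{C} is the problem studied in \cite{COP},
and follows from the SYZ theorem \cite{OAI5,EM}. The inequality
$\nu(L)\leq a(X)$ follows from \cite{OAI4} when $X$ is not uniruled and both
$L$ and $K_X+L$ are nef.

The $2$-forms that we need come from an elementary observation
(cf.\ \cite{Ca06}).

\begin{lemma}\label{twoform}
Let $j:W\to X$ be a holomorphic map of compact K\"ahler manifolds, generically
finite onto its image. If $W$ is not projective, then $j^*\tau\neq0$ for some
holomorphic $2$-form $\tau$ on $X$.
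\end{lemma}

\begin{proof}
Take $\eta\in H^2(X,\Q)$ whose $(1,1)$-part is K\"ahler. If $j^*$ kills
$H^{2,0}(X)$, then $j^*\eta$ is a rational $(1,1)$-class which is nef and of
positive volume. Hence $W$ is projective.
\end{proof}

We use freely that the cycle and Douady spaces of a space in $\mathcal C$ have
countably many irreducible components, all compact and in $\mathcal C$
\cite{Fu82}, and that a space with $a=0$ has finitely many prime divisors. We
also use the following fact \cite[\S12]{Ue}: if a line bundle is ample on the
general fibre of a fibration over a projective base, the total space is
Moishezon.

\section{Pseudo-effective and modified nef classes}

We write $dd^c=\frac{i}{2\pi}\partial\dbar$, and $\omega$ denotes a K\"ahler
form. The notions below are those of \cite{Bou04} and \cite{BDPP}.

\begin{definition}
A class $\alpha\in H^{1,1}(X,\R)$ is {\rm modified nef} if, for each
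$\varepsilon>0$, the class $\alpha+\varepsilon\{\omega\}$ contains a positive
current with analytic singularities which is smooth outside a subset of
codimension at least $2$.
\end{definition}

Such currents have $L^1$ coefficients. The restriction of a modified nef class
to a very general fibre of a fibration is modified nef, and its square has
nonnegative integral against closed positive forms.

A pseudo-effective class has a divisorial Zariski decomposition
$\alpha=P(\alpha)+\{N(\alpha)\}$, with $P(\alpha)$ modified nef and $N(\alpha)$
an effective real divisor. Every positive current in $\alpha$ dominates
$N(\alpha)$. The coefficients of $N(\alpha)$ are lower semicontinuous in
$\alpha$, and $N(\alpha)=0$ exactly when $\alpha$ is modified nef. The numerical
dimension $\nu(\alpha)$ is the largest $k$ such that the movable product
$\langle\alpha^k\rangle$ is nonzero. It equals $\nu(P(\alpha))$ and vanishes
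exactly when $P(\alpha)=0$. It does not decrease when one adds a
pseudo-effective class or pulls back to a cover.

\begin{lemma}\label{descent}
Let $p:X\to Z$ be a fibration of relative dimension $r$ onto a compact
manifold, submersive over a Zariski open set $Z^\circ$. Let $\Theta$ be a closed
positive $(1,1)$-current whose class vanishes on the smooth fibres, and let $v$
be the integral of $\omega^r$ on such a fibre. Then
\[
\Theta=p^*\lambda+\sum r_i[D_i],\qquad \lambda:=v^{-1}p_*(\Theta\wedge\omega^r),
\]
where $r_i\in\R$ and the $D_i$ are prime divisors lying over
$Z\setminus Z^\circ$.
\end{lemma}

\begin{proof}
The restriction of $\Theta$ to almost every fibre is positive and cohomologous
to zero, hence zero. In local product coordinates over $Z^\circ$, the purely
vertical coefficients of $\Theta$ thus vanish. Positivity then kills the mixed
coefficients, and closedness makes the others constant along the fibres. So
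$\Theta=p^*\lambda$ over $Z^\circ$. The support theorem applies to the closed
current $\Theta-p^*\lambda$, which has order zero.
\end{proof}

\begin{corollary}\label{bound}
Let $f:X\to B$ be a fibration onto a projective manifold, and let $\alpha$ be
pseudo-effective. If $P(\alpha)$ vanishes on the general fibre, then
$\nu(\alpha)\leq\dim B$.
\end{corollary}

\begin{proof}
By Lemma~\ref{descent}, $f^*c_1(A)-P(\alpha)$ is pseudo-effective when $A$ is
sufficiently ample on $B$.
\end{proof}

\begin{definition}
We say that $X$ has {\rm property (R)} if the only modified nef class in
$\NS(X)_\R$ is $0$.
\end{definition}

Under (R), a pseudo-effective class $\alpha\in\NS(X)_\R$ contains exactly one
positive current, namely the divisor $N(\alpha)$. The classes of the prime
divisors of $X$ are then linearly independent.

\begin{lemma}\label{R}
Let $p:X\to Z$ be a surjective holomorphic map of compact K\"ahler manifolds.
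\begin{itemize}
\item[\bf 1.] If $X$ has {\rm(R)}, so does $Z$.
\item[\bf 2.] If $Z$ has {\rm(R)} and $p$ is a fibration, every modified nef
class $\alpha\in\NS(X)_\R$ which vanishes on the general fibre is zero.
\end{itemize}
In particular, {\rm(R)} is a bimeromorphic invariant and descends along dominant
meromorphic maps.
\end{lemma}

\begin{proof}
Put $r=\dim X-\dim Z$. Call a divisor of $X$ contracted if its image has
codimension at least $2$.

1. Let $\beta\in\NS(Z)_\R$ be modified nef. Pulling back the currents in the
definition shows that $N(p^*\beta)$ is contracted. By (R),
$p^*\beta=\{N(p^*\beta)\}$. Hence $p_*(p^*\beta\cdot\omega^r)=0$, and $\beta=0$.

2. Apply Lemma~\ref{descent} to a positive current $\Theta\in\alpha$. Since
$p^*$ is an injective morphism of rational Hodge structures,
$\{\lambda\}\in\NS(Z)_\R$. If
$\Theta_\varepsilon\in\alpha+\varepsilon\{\omega\}$ is positive with $L^1$
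coefficients, then $p_*(\Theta_\varepsilon\wedge\omega^r)$ charges no divisor.
So $\{\lambda\}$ is modified nef, and $\lambda=0$. It follows that $\Theta$ is a
contracted effective divisor $E$.

Suppose that $E\neq0$. Let $k=\dim p(E)$, let $\gamma$ be the pull-back of a
K\"ahler class of $Z$, and put
$Q(x,y)=x\cdot y\cdot\gamma^k\cdot\omega^{\dim X-k-2}$. By the mixed Hodge index
theorem \cite{DN} and a passage to the limit, $Q$ has at most one positive
eigenvalue on $H^{1,1}(X,\R)$. We have $Q(\gamma,\gamma)>0$, $Q(\gamma,E)=0$ and
$Q(E,\omega)>0$. Therefore $Q(E,E)<0$, which is impossible for a modified nef
class.
\end{proof}

\section{Good minimal models and the algebraic reduction}

The first assertion below combines \cite{Ou}, \cite{OAI1,OAI2} and \cite{LR}.
The second is \cite{OAI1,OAI2}, in the form recalled in \cite{LR}. The third is
a case of \cite[Thm.~1.1]{HX}.

\begin{theorem}\label{mmp}
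Let $X$ be a non-uniruled compact K\"ahler manifold, and $\Delta$ a simple
normal crossing $\Q$-divisor with coefficients in $[0,1)$.
\begin{itemize}
\item[\bf 1.] $X$ is bimeromorphic to a {\rm good minimal model}: a compact
K\"ahler space $M$ with terminal singularities and semiample $K_M$, on which
every reflexive sheaf of rank one is $\Q$-Cartier.
\item[\bf 2.] On some modification of $X$, the positive part of the pull-back of
$K_X+\Delta$ is the class of a semiample $\Q$-line bundle.
\item[\bf 3.] For each K\"ahler class $\kappa$, the class $K_X+\Delta+\kappa$ has
a log terminal model. This is a bimeromorphic map onto a compact K\"ahler klt
space which extracts no divisor and contracts all components of
$N(K_X+\Delta+\kappa)$.
\end{itemize}
\end{theorem}

\begin{theorem}[\cite{BGL}]\label{bgl}
A compact K\"ahler klt space with torsion canonical sheaf has a quasi-\'etale
cover $T\times\prod W_j$, where $T$ is a torus, and each $W_j$ is either an
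irreducible symplectic variety or a Calabi--Yau variety with no reflexive forms
of degree $1$ or $2$.
\end{theorem}

The Calabi--Yau factors are Moishezon, by Kodaira's theorem applied to a
resolution.

\begin{corollary}\label{azero}
A non-uniruled compact K\"ahler manifold $W$ with $a(W)=0$ has a cover
$T\times\prod S_j$, with $T$ a torus and $S_j$ irreducible symplectic varieties
without divisors. Each $S_j$ is simple, and the profinite completion of
$\pi_1(S_{j,\reg})$ is finite.
\end{corollary}

\begin{proof}
After blowing up, the sum $D$ of all prime divisors of $W$ has simple normal
crossings. The class $\alpha=K_W+\frac12D$ contains an effective divisor with
support $D$. Semiample bundles are torsion when $a=0$, so $P(\alpha)=0$, and
$N(\alpha)$ has support $D$. So does $N(\alpha+\kappa)$ for a small K\"ahler
class $\kappa$. The corresponding log terminal model has no divisor, and its
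canonical sheaf is torsion because a multiple of it has a section. Apply
Theorem~\ref{bgl}; no Calabi--Yau factor can occur.

Let $S=S_j$ have dimension $2n$. Since $S$ has no divisor, every cover of $S$ is
bimeromorphic to a quasi-\'etale one. If $S$ were not simple, the total space of
a maximal covering family of subvarieties would be a cover of $S$, fibred over a
simple manifold of smaller dimension (see \cite{Ca26}). The latter is not
projective, so has a nonzero $2$-form. Its pull-back is degenerate, which
contradicts the definition of $S$.

Finally, $S$ has a quasi-\'etale cover all of whose quasi-\'etale covers are
\'etale \cite{CGGN}. They all have $\chi(\cO)=n+1$, hence degree one.
\end{proof}

To pass to $a(X)>0$ we need a known projectivity criterion (cf.\ \cite{CH}).

\begin{lemma}\label{proj}
Let $p:X\to Z$ be a fibration of compact K\"ahler manifolds whose smooth fibres
have $h^{1,0}=h^{2,0}=0$. Then some line bundle on $X$ is ample on these fibres.
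\end{lemma}

\begin{proof}
Every holomorphic $2$-form on $X$ comes from $Z$. So there is a rational class
$\eta=\kappa+p^*(\tau+\bar\tau)$, with $\kappa$ K\"ahler and
$\tau\in H^{2,0}(Z)$. Let $r$ be the relative dimension, and $v\in\Q$ the degree
of $\eta^r$ on a fibre. The $(2,0)$-part of $p_*(\eta^{r+1})$ is $(r+1)v\tau$.
Hence $(r+1)v\eta-p^*p_*(\eta^{r+1})$ is a rational $(1,1)$-class, and it is
K\"ahler on the fibres.
\end{proof}

Let $f:M\to B$ be a fibration from a normal compact K\"ahler space onto a
projective variety. For each irreducible component $\mathcal D$ of the space of
cycles contained in fibres of $f$, fix a K\"ahler resolution
$\widetilde{\mathcal D}$. We call a fibre $F=f^{-1}(b)$ {\em admissible} if the
following conditions hold. They exclude countably many proper subvarieties of
$B$.
\begin{itemize}
\item[(a)] $B$ is smooth at $b$, $F$ is normal, $F_{\reg}=F\cap M_{\reg}$, and
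$f$ is submersive along $F_{\reg}$.
\item[(b)] Near $b$, the relative Albanese map \cite{Ca85} of a resolution of
$M$ is a holomorphic map to a smooth family of tori, and induces the Albanese map
of each fibre.
\item[(c)] If $\mathcal D_b\neq\emptyset$, then $\widetilde{\mathcal D}\to B$ is
submersive over $b$, and each irreducible component of $\mathcal D_b$ is
bimeromorphic to a component of $\widetilde{\mathcal D}_b$. If the cycles of
$\mathcal D$ cover $F$, they cover $M$.
\end{itemize}

\begin{lemma}\label{spread}
A non-uniruled $X$ has a cover $M$, normal and K\"ahler, whose algebraic
reduction $f:M\to B$ is holomorphic and has an admissible fibre
$F=T\times W$, with $T$ and $W=\prod W_j$ as in Theorem~\ref{bgl}. The fibres
near $F$ have canonical singularities.
\end{lemma}

\begin{proof}
We may assume that the algebraic reduction $f:X\to B$ is holomorphic, with $B$
smooth. If $\dim B>0$, take $A$ very ample on $B$, and pull back the double cover
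branched along a general member of $|2A|$. The new canonical bundle is the
pull-back of $K_X+f^*A$. As $\kappa(X)\geq0$, we are reduced to the case
$\kappa(X)=a(X)$. The Iitaka fibration $f:M\to B$ of a good minimal model is then
its algebraic reduction. Its general fibres are terminal, with torsion canonical
sheaf.

Choose a smooth Zariski open set $B^\circ$ over which this description and (a)
hold, and over which $U=M_{\reg}\cap f^{-1}(B^\circ)$ is a topological fibre
bundle. By Artin's theorem on good neighbourhoods, we may take $B^\circ$
aspherical, with $\pi_1(B^\circ)$ an iterated extension of finitely generated
free groups. For each fibre $F$ over $B^\circ$ we get an exact sequence of
finitely generated groups
\[
1\longrightarrow\pi_1(F_{\reg})\longrightarrow\pi_1(U)\longrightarrow
\pi_1(B^\circ)\longrightarrow1.
\]
There are countably many connected finite \'etale covers of $U$. Each extends to
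a finite normal cover $M'\to M$, with Stein factorization $M'\to B'$. Choose
$b\in B^\circ$ such that, for all of them, the fibres above $b$ are admissible.

Let $\Gamma\subset\pi_1(F_{\reg})$ be the finite index subgroup given by
Theorem~\ref{bgl} for $F=f^{-1}(b)$. Let $\Gamma_0\subset\Gamma$ be a
characteristic subgroup of finite index in $\pi_1(F_{\reg})$. The group
$\pi_1(B^\circ)$ is good in the sense of \cite[I.2.6]{Se}. So $\pi_1(U)/\Gamma_0$
has a normal subgroup $\Pi$ of finite index which meets the finite group
$\pi_1(F_{\reg})/\Gamma_0$ trivially. The preimage of
$(\Gamma/\Gamma_0)\cdot\Pi$ in $\pi_1(U)$ has finite index, and meets
$\pi_1(F_{\reg})$ in $\Gamma$. The corresponding $M'$ is the required cover.
\end{proof}

\begin{lemma}\label{Wzero}
In this situation, $a(W)=0$. In particular, all $W_j$ are symplectic.
\end{lemma}

\begin{proof}
Otherwise $W$ has a complete linear system $|D|$ of Weil divisors of positive
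dimension. A deformation of the cycle $T\times D$ in $F$ has degree zero on the
general slice $T\times\{w\}$, so it again comes from $W$. A resolution of $W$ has
$q=0$, so $T\times|D|$ is an irreducible component of the cycle space of $F$. Let
$\mathcal D$ be a component of the relative cycle space containing it.

By (c), the Stein factorization of $\widetilde{\mathcal D}\to B$ has a smooth
rational fibre. By Lemma~\ref{proj}, $\widetilde{\mathcal D}$ is projective. By
(c) again, its cycles cover $M$. Send a general $x\in M$ to the set of parameters
in $\widetilde{\mathcal D}$ whose cycle contains $x$. This defines a meromorphic
map to a Chow variety of $\widetilde{\mathcal D}$. It is not constant on the
general fibre of $f$, because the cycles have smaller dimension than that fibre.
This contradicts the definition of the algebraic reduction.
\end{proof}

\begin{corollary}\label{corA}
Theorem~\ref{A} holds.
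\end{corollary}

\begin{proof}
Take $M$ and $F=T\times W$ as above, with $\dim W=2n$. Let
$g:M\dashrightarrow A$ be the relative Albanese map over $B$. It is holomorphic
near $F$, since the nearby fibres have rational singularities. On $F$ it is the
projection to $T$.

Apply Lemma~\ref{twoform} to resolutions of $M$ and of general slices
$W_j\subset F$. A general holomorphic $2$-form $\tau$ on the resolution of $M$ is
then nonzero on each $W_j$. The $W_j$ have no $1$-forms, so
$\tau|_F=\tau_T+\sum c_j\sigma_j$ with all $c_j\neq0$.

Fix $y_0\in T$, and coordinates $y_1,\dots,y_d$ on a neighbourhood $V$ of $y_0$
in $A$. The canonical form $\tau^n\wedge g^*(dy_1\wedge\dots\wedge dy_d)$ has no
zero on the regular part of $g^{-1}(y_0)=W$. A divisor which meets this fibre
does so in dimension at least $2n-1$, hence meets $W_{\reg}$. After shrinking
$V$, the form thus has no zero on $g^{-1}(V)_{\reg}$. There the fields
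$\partial/\partial y_i$ have holomorphic lifts, $\tau$-orthogonal to the fibres of
$g$. By normality they extend to vector fields on $g^{-1}(V)$. As $g$ is proper,
their flows give an isomorphism $g^{-1}(V)\simeq W\times V$, after shrinking $V$
again.

Replace $M$ by the graph of $g$. The graphs of the isomorphisms
$W\simeq g^{-1}(y)$, $y\in V$, lie in a compact irreducible component $Y$ of the
relative Douady space of $W\times M$ over $A$. The group $\operatorname{Aut}(W)$
is discrete, since the symplectic form turns vector fields into $1$-forms. So
these graphs are isolated in the fibres of $Y\to A$, and this map is generically
finite and surjective. The universal family gives a cover
$W\times Y\dashrightarrow M$.

We have $\kappa(Y)=a(Y)=\dim B$. Replace $Y$ by a good minimal model. The general
fibre $\Phi$ of its Iitaka fibration is terminal, has torsion canonical sheaf,
and maps onto a torus with finite general fibres. The pull-back of the volume
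form of the torus has no zero. By purity the map is \'etale, so $\Phi$ is a torus.
We resolve $Y$ away from the general fibres. It remains to apply
Corollary~\ref{azero} to a resolution of $W$, and to include its torus factor in
$Y$.
\end{proof}

The biregular version uses the global Weinstein splitting theorem.

\begin{theorem}[\cite{DPPT}]\label{weinstein}
If a compact K\"ahler Poisson manifold has a compact symplectic leaf with finite
fundamental group, then it has a finite \'etale cover $H\times Y$, where $H$ is
the universal cover of that leaf.
\end{theorem}

\begin{corollary}\label{corB}
Theorem~\ref{B} holds.
\end{corollary}

\begin{proof}
By Theorem~\ref{mmp}, $K_X$ is semiample. Let $f:X\to B$ be the Iitaka
fibration, submersive over $B^\circ$. Over a ball in $B^\circ$, the
Beauville--Bogomolov cover of one fibre extends, and its factors deform
separately. If a hyperk\"ahler factor is nonprojective at one point of the ball,
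its symplectic form comes from $X$ by Lemma~\ref{twoform}. Its period is then
constant, so it is nonprojective over the whole ball. The nonprojective
hyperk\"ahler factors therefore define a regular foliation $\mathcal G$ on
$f^{-1}(B^\circ)$, of rank $2n$ say. Its leaves are compact, and are finite
\'etale quotients of the product of these factors.

By compactness of the cycle space, the general leaves are the fibres of a
meromorphic fibration $g:X\dashrightarrow Z$. So $\mathcal G$ extends to a
saturated subsheaf of $T_X$. A general $2$-form $\tau$ on $X$ is nondegenerate on
the general leaf. We claim that it is nondegenerate on $\mathcal G$ at the
general point of every prime divisor $D$.

Suppose not. Then $D$ does not dominate $Z$. By flattening, we can choose a smooth
model of $Z$ on which $D$ dominates a divisor. In local coordinates at general
points, $D=\{t=0\}$ and $g^*z_1=t^e$. Put $dz=dz_1\wedge\dots\wedge dz_{\dim Z}$.
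Choose $s\in H^0(X,mK_X)$ not vanishing identically on $D$. Since
$\tau^n\wedge g^*dz$ trivializes $K_X$ along the general leaf,
\[
s=g^*u\cdot(\tau^n\wedge g^*dz)^{\otimes m}
\]
for a meromorphic function $u$. The integral of $(\tau\wedge\bar\tau)^n$ on the
general leaf is a nonzero constant, so $|u|^{2/m}$ is locally integrable by
Fubini's theorem. The order $k$ of $u$ along $\{z_1=0\}$ thus exceeds $-m$. Now
$g^*dz=t^{e-1}\gamma$, where $\gamma$ is holomorphic and has $\mathcal G$ in its
kernel. By assumption, $\tau^n\wedge\gamma$ vanishes on $D$. Hence $s$ vanishes on
$D$ to order at least $e(k+m)>0$, a contradiction.

The inverse of $\tau|_{\mathcal G}$ is thus a Poisson bivector defined outside
codimension $2$. It extends to $X$, and Theorem~\ref{weinstein} applies. The
assertion on $Y$ follows from the uniqueness of the Beauville--Bogomolov factors.
\end{proof}

\section{Line bundles on symplectic varieties and on families of tori}

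A {\em primitive symplectic variety} is a compact K\"ahler space $S$ with
rational singularities and $h^1(\cO_S)=0$, whose reflexive $2$-forms are the
multiples of a form $\sigma$ which is symplectic on $S_{\reg}$. Let $\dim S=2n$.
We use the following facts from \cite{BL}.

The lattice $\Lambda=H^2(S,\Z)/\text{torsion}$ carries the Beauville--Bogomolov
form $q$, of signature $(3,b_2-3)$. On $(1,1)$-classes, $q(\beta)$ is a positive
multiple of $\int\beta^2(\sigma\bar\sigma)^{n-1}$. Locally trivial deformations
admit simultaneous resolutions, and the period map identifies their base with an
open subset of the quadric $\{q=0\}\subset\PP(\Lambda_\C)$. A line bundle extends
over the locus where its class stays orthogonal to the period. If $q(L)>0$ for a
line bundle $L$, then $S$ is projective, and $L$ or $L^{-1}$ is big (see also
\cite{LMP}).

\begin{theorem}[\cite{OAI3}]\label{genab}
On a projective klt variety with trivial canonical sheaf, every nef line bundle
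is numerically equivalent to a semiample $\Q$-line bundle.
\end{theorem}

\begin{theorem}[\cite{Ma}; \cite{KL} in the singular case]\label{mats}
Let $L$ be a semiample line bundle on a $\Q$-factorial terminal primitive
symplectic variety, with $c_1(L)\neq0$ and $q(L)=0$. Then the Lagrangian
fibration defined by a multiple of $L$ extends to the small locally trivial
deformations to which $L$ extends, and is defined there by a fixed multiple of
$L$.
\end{theorem}

\begin{proposition}\label{symp}
Let $S$ be an irreducible symplectic variety with $a(S)=0$. Then its smooth
K\"ahler models have property {\rm(R)}.
\end{proposition}

\begin{proof}
Replace $S$ by a good minimal model. There $\sigma^n$ has no zero, so $S$ is
primitive symplectic. Let $\mu:\widetilde S\to S$ be a resolution which is an
isomorphism over $S_{\reg}$. Suppose that
$\alpha=\mu^*\beta+\sum e_i\{E_i\}$ is a nonzero modified nef class in
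$\NS(\widetilde S)_\R$, where the $E_i$ are the exceptional divisors and
$\beta\in\NS(S)_\R$. Then $\beta\neq0$ by the negativity lemma.

The form $\sigma|_{E_i}$ comes generically from $\mu(E_i)$ \cite{KS}, which has
codimension at least $3$. So $\sigma^{n-1}|_{E_i}=0$, and $q(\beta)$ is a positive
multiple of $\int\alpha^2(\sigma\bar\sigma)^{n-1}\geq0$. Since $S$ is not
projective, $q$ is negative semidefinite on $\NS(S)$. Its kernel, a rational
subspace, is therefore nonzero. We get a line bundle $L$ whose class $\ell\neq0$
is isotropic. Changing its sign if necessary, we choose a K\"ahler class $\kappa$
with $q(\kappa,\ell)=1$.

Let $(S_t,L_t)_{t\in\Delta}$ be the locally trivial deformation of the pair, over
a small connected neighbourhood of $[\sigma]$ in
$\{q=0\}\cap\PP(\ell^\perp)$. We shall find a projective $S_t$ on which $\ell$ is
nef.

Fix a bounded neighbourhood of $\ell$ in $\Lambda_\R$. Let $D$ be an effective
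$\Q$-Cartier $\Q$-divisor on some $S_t$, with class in this neighbourhood. Its
pull-back to the simultaneous resolution has bounded mass, hence bounded
multiplicities. As $S_t$ has canonical singularities, there is $c>0$, independent
of $t$ and $D$, such that $(S_t,cD)$ is klt.

Let $\Lambda^\vee\subset\Lambda_\Q$ be the dual lattice. Choose $x\in\Lambda_\Q$
close to $\kappa$, with
\begin{equation}\label{choice}
q(x,\ell)=1,\qquad
x\notin\tfrac1d\Lambda^\vee+\R\ell\quad\text{for all integers }1\leq d\leq 8n/c.
\end{equation}
This is possible, because we only remove a locally finite union of lines from an
affine space of dimension $b_2-1\geq3$. The period $\sigma-q(\sigma,x)\ell$ lies
in $\Delta$ and is orthogonal to the hyperbolic plane $\Pi=\Q\ell+\Q x$. A very
general nearby period $t\in\Pi^\perp$ satisfies $\NS(S_t)_\Q=\Pi$. In particular
$S_t$ is projective. Let $h$ be an ample class on it.

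Suppose that $\ell$ is negative on an extremal ray $R$ of the cone of curves of
$S_t$. For small rational $\delta>0$, the class $\ell+\delta h$ lies in the
positive cone, so it is the class of an effective $\Q$-divisor $D$. We may assume
that $D\leq\frac12\ell$ on $R$. Kawamata's bound \cite{Ka}, applied to
$(S_t,cD)$, gives a curve $C$ in $R$ with $-cD\cdot C\leq4n$. Thus
$d:=-\ell\cdot C$ satisfies $1\leq d\leq8n/c$. The class
$C^\vee\in\Lambda^\vee$ dual to $C$ is of type $(1,1)$, so it lies in $\Pi$. Hence
$x\in-\frac1dC^\vee+\Q\ell$, contrary to \eqref{choice}.

So $L_t$ is nef. It is semiample by Theorem~\ref{genab}, since
$h^1(\cO_{S_t})=0$. By Theorem~\ref{mats}, there is $m>0$ such that
$h^0(S_u,L_u^m)\geq2$ for all $u$ near $t$. This closed analytic condition then
holds on all of $\Delta$, which contradicts $a(S)=0$.
\end{proof}

\begin{proposition}\label{tori}
Assume that the algebraic reduction $Y\to B$ of a compact K\"ahler manifold is
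holomorphic, and that its general fibre $T_b$ is a torus. Then every
pseudo-effective line bundle $L$ on $Y$ is numerically trivial on $T_b$.
\end{proposition}

\begin{proof}
Over the smooth locus $B^\circ$, the class $c_1(L)|_{T_b}$ is a semipositive
Hermitian form. This holds for almost all $b$ by restricting a current, and for
all $b$ by continuity. Its imaginary part is integral and locally constant, so its
kernel defines a family of subtori $T'_b\subset T_b$. The form descends to a
polarization of $A_b=T_b/T'_b$.

The translates of the $T'_b$ fill a Zariski open subset of a component of the
relative cycle space. The family $(A_b)$ thus has a smooth compactification $A$ in
$\mathcal C$. After modifying $Y$ over $B\setminus B^\circ$, we get a fibration
$p:Y\to A$, submersive over $B^\circ$.

By Lemma~\ref{descent}, $c_1(L)=p^*\lambda+\sum r_i\{D_i\}$, with
$\lambda\in H^2(A,\R)$ and with $D_i$ lying over $B\setminus B^\circ$. This linear
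equation has rational coefficients, so we may take $\lambda$ and the $r_i$
rational. The class $\lambda$ is then of type $(1,1)$, because $p^*\lambda$ is. A
multiple of $\lambda$ is the class of a line bundle which is ample on $A_b$. So
$A$ is Moishezon, $\dim A\leq a(Y)=\dim B$, and $A_b$ is a point.
\end{proof}

\begin{corollary}\label{nonuni}
Let $X$ be non-uniruled. Then $\nu(L)\leq a(X)$ for every pseudo-effective line
bundle $L$. If $X$ is moreover strongly regular, it has property {\rm(R)}.
\end{corollary}

\begin{proof}
By Theorem~\ref{A} and Lemma~\ref{R}, we may assume that
$X=\prod\widetilde S_j\times Y$, where $\widetilde S_j$ resolves $S_j$ and the
base $B$ of $Y$ is smooth. The general fibre over $B$ is
$F=\prod\widetilde S_j\times T_b$, and $H^2(F)$ is the direct sum of the groups
$H^2$ of the factors.

The class $P(L)$ vanishes on a very general slice $\widetilde S_j$, by
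Proposition~\ref{symp}. Proposition~\ref{tori}, applied to almost any slice $Y$,
shows that $c_1(L)$ vanishes on $T_b$. So does $P(L)$, because $P(L)$ and $N(L)$
both restrict to pseudo-effective classes on a very general slice $T_b$.
Corollary~\ref{bound} gives the first assertion.

In the strongly regular case $Y$ is a point, and the same restriction to slices
shows that every modified nef class in $\NS(X)_\R$ is zero.
\end{proof}

\section{Positivity of direct images and uniruled manifolds}

We prove Theorem~\ref{D} by dominating $X$ with a principal bundle over a product
of symplectic varieties. Property (R) will be carried up first to the associated
bundle of flag varieties, and then along a Borel subgroup, one dimension at a
time. Both steps rely on the following theorem.

\begin{theorem}[\cite{BP,PT,HPS}; \cite{CP} for the last assertion]\label{direct}
Let $p:X\to U$ be a projective fibration of complex manifolds, and $(L,h)$ a line
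bundle on $X$ with a singular metric of positive curvature current. The
fibrewise $L^2$ metric on
$\mathcal H=p_*(K_{X/U}\otimes L\otimes\mathcal I(h))$ is Griffiths semipositive,
in the singular sense. The induced metrics on $\det\mathcal H$ and on rank one
quotients of $\mathcal H$ have positive curvature currents. On an open set where
$\mathcal H$ is locally free and $\det\mathcal H$ has zero curvature, the metric
is smooth and flat.
\end{theorem}

We apply it to a positive current in a class $c_1(L)+p^*\beta$, where $\beta$ is a
real $(1,1)$-class on a compact K\"ahler base. Over a ball, such a current is the
curvature of a metric on $L$. These local metrics can be chosen to differ by the
exponentials of pluriharmonic functions on the base. So the curvature of
$\det\mathcal H$ is a global positive current, of class
$c_1(\mathcal H)+(\operatorname{rk}\mathcal H)\beta$. The same remark applies to
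rank one quotients.

\begin{proposition}\label{step}
Let $Z$ be a compact K\"ahler manifold with property {\rm(R)} and
$H^1(Z,\cO_Z)=0$. Let $0\to A\to E\to\cO_Z\to0$ be an extension by a line bundle
$A$, and let $p:X\to Z$ be the bundle of lines in $E$. Assume that the extension
splits, or that $A$ has a nonzero meromorphic section. If $a(X)=0$, then $X$ has
property {\rm(R)}.
\end{proposition}

\begin{proof}
Let $D_\infty\subset X$ be the section given by $A$. Its complement is an affine
bundle under $A$, on which we use local affine coordinates $x$. Suppose that
$\alpha\in\NS(X)_\R$ is modified nef and nonzero. By Lemma~\ref{R}, it has
positive degree on the fibres. After scaling,
$\alpha=3\{D_\infty\}+p^*\beta$ with $\beta\in\NS(Z)_\R$. There are thus positive
currents
\[
\Theta_\varepsilon\in3\{D_\infty\}+p^*\beta_\varepsilon,\qquad
\beta_\varepsilon\to\beta,
\]
with analytic singularities in codimension at least $2$. Each of them is smooth
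over the complement of a proper analytic set $\Sigma\subset Z$, which depends on
$\varepsilon$ and which we take to contain all divisors of $Z$. We shall see that
the barycentres of $\Theta_\varepsilon$ in the fibres can be corrected to a
meromorphic section.

\smallskip\noindent{\em Step 1: two positive currents on $Z$.}
We have $K_{X/Z}=p^*A^{-1}(-2D_\infty)$. The bundle
$\mathcal H=p_*K_{X/Z}(3D_\infty)$ has the local frame $(dx,x\,dx)$, and is an
extension
\[
0\to A^{-1}\to\mathcal H\to A^{-2}\to0.
\]
Over a ball, let $\varphi$ be a potential of $\Theta_\varepsilon$ on the affine
part, such that $\varphi-3\log|x|^2$ is a potential near $D_\infty$. Outside
$\Sigma$, define by integration on the fibres
\[
m=\int e^{-\varphi},\qquad c=\frac1m\int x\,e^{-\varphi},\qquad
v=\int|x-c|^2e^{-\varphi}.
\]
The $L^2$ metric induces $v$ on the quotient $A^{-2}$, and $mv$ on
$\det\mathcal H$. The multiplier ideal is trivial over $Z\setminus\Sigma$, and
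semipositivity passes from a subsheaf of full rank to $\mathcal H$. So
Theorem~\ref{direct} gives positive currents on $Z$,
\[
R_1=-dd^c\log v\in\beta_\varepsilon-2c_1(A),\qquad
R_2=-dd^c\log(mv)\in2\beta_\varepsilon-3c_1(A).
\]
The limits of these two classes are pseudo-effective and lie in $\NS(Z)_\R$. By
(R), they are the classes of effective real divisors $N_1$ and $N_2$, equal to
their own negative parts. Consequently
\begin{equation}\label{classA}
c_1(A)=\{N_2-2N_1\}.
\end{equation}
The coefficients of $N_2-2N_1$ are rational, by linear independence. As
$H^1(Z,\cO_Z)=0$, some power $A^k$ has a nonzero meromorphic section $s$. If the
extension splits, $x^k/s$ is a nonconstant meromorphic function on $X$, a
contradiction.

From now on, let $s$ be a nonzero meromorphic section of $A$ itself. By
\eqref{classA}, its divisor is $N_2-2N_1$.

\smallskip\noindent{\em Step 2: an integrability estimate.}
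The expression $w=|s|^2m/v$ does not depend on the local choices, and
\[
dd^c\log w=2(R_1-[N_1])-(R_2-[N_2]).
\]
Fix a small $\delta>0$. By lower semicontinuity of the negative part,
$R'_i=R_i-(1-\delta)[N_i]$ is positive for small $\varepsilon$. Its mass is
$O(\delta)+o(1)$ as $\varepsilon\to0$. We have
\[
dd^c\log w=(2R'_1+\delta[N_2])-(R'_2+2\delta[N_1]).
\]
Choose $\delta$, and then $\varepsilon$, so small that the first bracket has all
its Lelong numbers less than $1$. Local potentials of the second bracket are
bounded above. Skoda's integrability theorem then gives
\begin{equation}\label{skoda}
w^{-1}\in L^1(Z).
\end{equation}
We keep this $\varepsilon$ fixed.

\smallskip\noindent{\em Step 3: correction of the barycentre.}
The local functions $c$ define a smooth section of the affine bundle over
$Z\setminus\Sigma$. There $\theta=\dbar c/s$ is a scalar $\dbar$-closed
$(0,1)$-form. The orthogonal splitting of $\mathcal H\to A^{-2}$ is given by
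$(x-c)\,dx$. The curvature formula for a quotient of a semipositive bundle
therefore yields
\begin{equation}\label{second}
R_1\geq\frac{i}{2\pi}\,w\,\bar\theta\wedge\theta\qquad\text{on }Z\setminus\Sigma.
\end{equation}
By \eqref{skoda} and the Cauchy--Schwarz inequality, $\theta\in L^1(Z)$.

We check that $\dbar\theta=0$ across $\Sigma$. Let $\psi$ be a
quasi-plurisubharmonic function with analytic singularities exactly along
$\Sigma$. Put $\chi_j=\chi(\psi+j)$, where $\chi$ is smooth, equal to $0$ on
$(-\infty,0]$ and to $1$ on $[1,\infty)$. Let $\rho$ vanish on $(-\infty,0]$ and
satisfy $\rho''=(\chi')^2$. Then $\rho'$ is nonnegative and bounded, so
\[
\tfrac{i}{2\pi}\,\partial\chi_j\wedge\dbar\chi_j\leq
dd^c\bigl(\rho(\psi+j)\bigr)+C\omega,
\]
and $\rho(\psi+j)$ is smooth on $Z$. Let $d=\dim Z\geq2$. By \eqref{second} and
Stokes' formula,
\[
\int_Z w\,|\dbar\chi_j\wedge\theta|^2\,\omega^d\leq
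C'\int_Z R_1\wedge i\,\partial\chi_j\wedge\dbar\chi_j\wedge\omega^{d-2}\leq C'',
\]
with constants independent of $j$. The integral of $w^{-1}$ on the support of
$d\chi_j$ tends to $0$. So $\dbar(\chi_j\theta)=\dbar\chi_j\wedge\theta$ tends to
$0$ in $L^1$, as required.

Since $H^1(Z,\cO_Z)=0$, Green's operator gives $u\in L^1(Z)$ with
$\dbar u=\theta$. Then $c-us$ is a holomorphic section of the affine bundle over
$Z\setminus\Sigma$. As $\varphi$ has analytic singularities, $|c|$ is locally
bounded by a negative power of the distance to $\Sigma$. So $c-us$ becomes
locally integrable after multiplication by a nonzero holomorphic function, and is
therefore meromorphic on $Z$. Now $(x-c+us)/s$ is a nonconstant meromorphic
function on $X$, a contradiction.
\end{proof}

The next lemma is a form of Fujiki's description of fibre spaces of algebraic
dimension zero as almost homogeneous bundles \cite{Fu83}.

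\begin{lemma}\label{torsor}
Let $X\to Z$ be a fibration of compact K\"ahler manifolds with rationally
connected general fibres, and assume that $a(X)=0$. After base change by a cover
of $Z$, there are a connected linear algebraic group $G$, and a variety $Q$
projective over $Z$, such that:
\begin{itemize}
\item[\bf 1.] $Q$ is the closure of a principal $G$-subbundle, defined over a
Zariski open set, in the compactified frame bundle of a vector bundle on $Z$;
\item[\bf 2.] $a(Q)=0$, and no proper subvariety of $Q$ meeting this principal
bundle dominates $Z$;
\item[\bf 3.] $Q$ dominates $X$ meromorphically.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{proj}, after modifying $Z$, the manifold $X$ is bimeromorphic over
$Z$ to a subvariety of the bundle of lines in a vector bundle $E$, of rank $N$
say. Compactify the frame bundle of $E$ as the bundle of lines in
$E^{\oplus N}\oplus\cO_Z$. Among the irreducible subvarieties which meet the frame
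bundle and dominate $Z$, choose $Q$ of minimal dimension.

If $a(Q)>0$, then $Q$ is covered by divisors. By minimality, the general ones map
onto divisors of $Z$, of which there are only finitely many. This is absurd, so
$a(Q)=0$. Every meromorphic map from $Q$ to a Chow variety is thus constant.

In particular, $G=\{g\in\mathrm{GL}_N\,;\,eg\in Q\}$ does not depend on the
general frame $e\in Q$. Hence $gG=G$ for general $g\in G$. So $G$ is an algebraic
group, and $Q$ is generically a principal $G$-bundle. Replacing $Z$ by a smooth
model of the Stein factorization of $Q\to Z$ makes $G$ connected.

Likewise, the subvariety $V=e^{-1}(X_z)\subset\PP^{N-1}$ does not depend on the
general frame $e\in Q_z$. The $G$-invariant rational functions on $V$ define
meromorphic functions on $X$, so they are constant. By Rosenlicht's theorem, $V$
has a dense orbit $Gv$. The map $e\mapsto e(v)$ is dominant.
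\end{proof}

For an algebraic subgroup $H\subset G$, Chevalley's theorem embeds the generic
quotient $Q/H$ in a projective bundle over $Z$. Let $X_H$ be a K\"ahler resolution
of its closure, which leaves the smooth locus unchanged. We arrange, by further
modifications, that the finitely many natural maps $X_H\to X_{H'}$ which we use
are holomorphic. If $H$ is parabolic, the general fibre of $X_H\to Z$ is $G/H$,
and no proper subvariety of $X_H$ dominates $Z$.

\begin{proposition}\label{flag}
Assume in addition that $Z$ is a resolution of a normal space $S$ without
divisors, and that $\pi_1(S_{\reg})$ has finite profinite completion. If $H$ is a
Borel subgroup of $G$, then $X_H$ has property {\rm(R)} whenever $Z$ has.
\end{proposition}

\begin{proof}
By Lemma~\ref{R}, it suffices to show that every pseudo-effective class in
$\NS(X_H)_\R$ vanishes on the general fibre $G/H$. Suppose that one does not.

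\smallskip\noindent{\em Step 1: reduction to a maximal parabolic subgroup.}
The restriction of this class to $G/H$ is nef. So it is the pull-back of a
K\"ahler class on $G/P_1$, for a proper parabolic subgroup $P_1$.
Lemma~\ref{descent} gives a pseudo-effective class $\lambda\in\NS(X_{P_1})_\R$
which is K\"ahler on the general fibre. Let $P\supset P_1$ be a maximal proper
parabolic subgroup, and let $\pi:X_{P_1}\to X_P$ have relative dimension $r$.

Take positive currents $\Theta_\varepsilon\in\lambda+\varepsilon\{\omega\}$ with
analytic singularities. Each is smooth over a Zariski open subset of $Z$. The
trivial extensions of $\Theta_\varepsilon^{r+1}$ are closed and positive, with
bounded mass \cite{Bou02}. The class of $\pi_*\Theta_\varepsilon^{r+1}$ agrees
with $\pi_*(\lambda+\varepsilon\{\omega\})^{r+1}$ on a Zariski open subset of
$X_P$. These two classes thus differ by a combination of divisors, and no divisor
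dominates $Z$. A limit gives a pseudo-effective class $\alpha\in\NS(X_P)_\R$. On
the general fibre $G/P$ it equals $\pi_*\lambda^{r+1}$, which is K\"ahler there.

\smallskip\noindent{\em Step 2: flatness.}
Let $p:X_P\to Z$ be the projection. Since $\operatorname{Pic}(G/P)=\Z$, we may
scale $\alpha$ so that
\[
\alpha=-2c_1(K_{X_P/Z})+\{V\}+p^*\beta,
\]
where $\beta\in\NS(Z)_\R$ and $V$ is a real divisor. After adding an effective
divisor, we may assume that $V$ is integral. Apply Theorem~\ref{direct} to
$L=K_{X_P/Z}^{-2}(V)$ and to a positive current in $\alpha$. The zero set of the
multiplier ideal does not dominate $Z$. So the general fibre of $\mathcal H$ is
$H^0(G/P,-K_{G/P})$, and $X_P$ embeds generically in $\PP(\mathcal H)$.

The curvature of $\det\mathcal H$ is a positive current with class in
$\NS(Z)_\R$. By (R), it is a divisor. Hence $\mathcal H$ is projectively unitary
flat on a Zariski open set $U$, which we may regard as a subset of $S_{\reg}$.
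Since $S$ has no divisor, $S\setminus U$ has codimension at least $2$, and
$\pi_1(U)=\pi_1(S_{\reg})$. The monodromy group is finitely generated and linear,
hence residually finite. By hypothesis, it is then finite.

On a finite normal cover $S'$ of $S$, the bundle of algebras
$\operatorname{End}\mathcal H$ thus has a flat trivialization over $U$. This
trivialization extends, across codimension $2$, to the reflexive sheaf on $S'$
which $\operatorname{End}\mathcal H$ defines. So $\PP(\mathcal H)$ becomes
bimeromorphic over $S'$ to a product with a projective space. A cover of $X_P$
then has a nonconstant meromorphic function, which contradicts $a(Q)=0$.
\end{proof}

\begin{corollary}\label{corD}
Every strongly regular compact K\"ahler manifold has property {\rm(R)}. Hence
Theorem~\ref{D} holds.
\end{corollary}

\begin{proof}
Let $X\dashrightarrow Z$ be the rational quotient. Its base is not uniruled
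\cite{GHS,Ca04}, and it is strongly regular. By Lemma~\ref{R}, we are free to
replace $X$ and $Z$ by covers. By Theorem~\ref{A} and Corollary~\ref{azero}, we
may assume that $Z$ resolves a space $S$ as in Proposition~\ref{flag}. This
condition survives the base change of Lemma~\ref{torsor}. By
Corollary~\ref{nonuni}, $Z$ has (R). So $X_H$ has (R), where $H$ is a Borel
subgroup.

Choose a chain $H=H_0\supset H_1\supset\dots\supset H_l=\{1\}$ of subgroups, each
normal in the preceding one, with quotients $\C^*$ or $\C$. Each $X_{H_i}$ has
algebraic dimension zero. It has no $1$-form, since its general fibre over $Z$ is
unirational. The map $X_{H_{i+1}}\to X_{H_i}$ compactifies a principal bundle
under $\C^*$ or $\C$. After modifying the base, it is bimeromorphic to a
$\PP^1$-bundle as in Proposition~\ref{step}. Indeed, for $\C^*$ the two boundary
sections give a split model. For $\C$ the boundary section gives the extension,
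and the generator of the action gives a meromorphic section of $A$.

By induction, all $X_{H_i}$ have (R). The last one is bimeromorphic to $Q$, which
dominates $X$. So $X$ has (R). A nef line bundle on $X$ is then numerically
trivial, and it is torsion because $H^1(X,\cO_X)=0$.
\end{proof}

\begin{corollary}\label{corC}
Theorem~\ref{C} holds.
\end{corollary}

\begin{proof}
The pull-back of an ample bundle by the algebraic reduction has $\nu\geq a(X)$.
For non-uniruled $X$, the opposite inequality is Corollary~\ref{nonuni}. In the
other case, make the algebraic reduction holomorphic with smooth base. The
restriction of $P(L)$ to the very general fibre is modified nef, hence zero by
Corollary~\ref{corD}. Corollary~\ref{bound} concludes.
\end{proof}

\begin{remark}\label{sharp}
Theorem~\ref{C} fails when rational curves and tori are both allowed. Let $T$ be
a torus of positive dimension with $a(T)=0$, and let $M\in\operatorname{Pic}^0(T)$
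have infinite order. Then $X=\PP(\cO_T\oplus M)$ has $a(X)=0$, while $\cO_X(1)$ is
semipositive with $\nu=1$. For the same reason, the hypothesis
$H^1(Z,\cO_Z)=0$ cannot be removed from Proposition~\ref{step}.
\end{remark}

\begin{remark}
Theorem~\ref{A} reduces the non-uniruled part of the classification to families
of tori over projective varieties and to the varieties $S_j$. We do not classify
the latter, and we do not prove that they have finitely many deformation types in
each dimension.
\end{remark}

\end{document}
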